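# Exact results for the magnetization plateaus of the spin-S chain with single ion anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the antiferromagnetic chain of arbitrary spin $S$, with exchange anisotropy $|\Delta|\le1$ and single ion anisotropy $D\ge0$, without numerical input. We prove that a magnetization step of a finite chain is at most twice as wide as the excitation gap at fixed magnetization. It follows that a plateau can occur only where $S-m$ is an integer, $m$ being the magnetization per site. For $S=3/2$, the only possible plateau below the saturation value $M_S$ is therefore at $|M|=M_S/3$. Below saturation, the chain is gapped exactly in the interior of a plateau, and the gap equals the distance in field to the nearer edge. The plateau width is continuous in $\Delta$ and $D$, and a ring of $L$ sites determines it within $12\pi S(S+1)/\sqrt L$. The level crossings used to locate the phase boundaries can accumulate only at zeros of the width. Every allowed plateau appears above an explicit value of $D$.

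## I. Introduction

The quantization of magnetization plateaus is a basic question in the physics of quantum spin chains. Oshikawa, Yamanaka and Affleck [1] used the Lieb-Schultz-Mattis twist [2] to obtain the condition $p(S-m)=\text{integer}$, where $p$ is the period of the ground state. Their argument leaves $p$ undetermined. Moreover, the twist produces a low-lying state of the *same* magnetization, whereas a plateau is a gap to states of *different* magnetization.

The standard example is

$$
H=\sum_{j=1}^{L}\left(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta S^z_jS^z_{j+1}\right)+D\sum_{j=1}^L(S^z_j)^2, \tag{1}
$$

with a Zeeman term $-h\hat M$, where $\hat M=\sum_jS_j^z$. We take a ring of even length $L\ge4$ and write $M_S=SL$.

For $S=3/2$ and $\Delta=1$, Sakai and Takahashi [3] found numerically a plateau at $M_S/3$ for $D>0.93$. Kitazawa and Okamoto [4] applied level spectroscopy [5] to rings with $L\le14$ and found three regions. There is no plateau below $D_{c1}=0.387$, a magnetized valence-bond-solid (VBS) plateau up to $D_{c2}=0.943$, and a large-$D$ plateau beyond it. They also treated $0\le\Delta\le1$. The intermediate region was later interpreted as a symmetry-protected phase [6], and a similar region was found for $S=2$ [7]. For $S=3/2$ and $\Delta$ well above 1, plateaus with $p=2$ have been reported at $M_S/3$ and $2M_S/3$ [8].

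These phase diagrams connect finite-size spectra to the infinite chain through an assumed continuum theory. On the rigorous side, perturbation theory gives a gap for sufficiently large $D$ [9]. The recent computer-assisted proof of the $S=1$ Haldane gap [10] and its extensions [11,12] rest on a form of reflection positivity that is lost when (1) is placed in a uniform field. Here we derive exact results for every $S$ and every magnetization, throughout the region

$$
|\Delta|\le1,\qquad D\ge0, \tag{2}
$$

which contains the whole phase diagram of Ref. [4].

Our tool is the quantum Lee-Yang property [13,14]. It was recently used to prove gaps induced by a field along the Lee-Yang axis [15,16]. For (1) that field would be staggered and transverse, and those bounds vanish without it. We combine the property instead with the conservation of $\hat M$.

Section II represents the states by polynomials. Section III derives the basic inequality for finite rings and applies it to the infinite chain, to the level crossings and to large $D$. Section IV gives a summary and an extension to a staggered field.

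## II. Polynomial representation

Rotate every second spin by $\pi$ about the $z$ axis, and call the resulting Hamiltonian $\tilde H$. Its off-diagonal elements in the $S^z$ basis are nonpositive and connect all configurations of a given magnetization $M$. The lowest state $\psi_M$ of each sector is therefore unique and has positive coefficients [17].

Write each spin as a sum of $2S$ spins $\boldsymbol s_a$ of magnitude $1/2$, with $a=1,\dots,n$ and $n=2SL$. The physical states are those symmetric within each site. On them,

$$
(S_j^z)^2=\text{const}-2\sum_{a<b\,\in\, j}(s_a^xs_b^x+s_a^ys_b^y).
$$

Under (2), $\tilde H$ is thus, up to a constant, the restriction to an invariant subspace of a sum of terms

$$
-J_{ab}\,(s_a^xs_b^x+s_a^ys_b^y-\Delta_{ab}s_a^zs_b^z),\qquad J_{ab}\ge0,\quad|\Delta_{ab}|\le1. \tag{3}
$$

We identify the configuration whose up spins form the set $Y$ with the monomial $\prod_{a\in Y}z_a$. A state becomes a polynomial of degree at most one in each variable. The sector $M$ consists of homogeneous polynomials of degree $N=M+M_S$.

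A polynomial is called *stable* if it does not vanish when all its variables have positive imaginary part. We use the following standard facts [18]. Multiplication of stable polynomials, identification of two variables, differentiation, substitution of a real value, and limits at bounded degree all give a stable polynomial or zero.

We now show that

$$
e^{-t(\tilde H-h\hat M)}\ \text{ preserves stability for }t\ge0\text{ and real }h. \tag{4}
$$

This is a form of the Asano-Suzuki-Fisher theorem [13] (see also Refs. [14,19]). We include a proof for completeness.

Consider $\exp[t(s_1^xs_2^x+s_1^ys_2^y-\Delta s_1^zs_2^z)]$. Up to a positive factor, it multiplies $1$ and $z_1z_2$ by $A=e^{-t\Delta/2}$. It sends $z_1$ to $Bz_1+Cz_2$ and $z_2$ to $Bz_2+Cz_1$, where $B=\cosh(t/2)$ and $C=\sinh(t/2)$. Its action on $f$ is therefore

$$
(\partial_{u_1}+\partial_{w_1})(\partial_{u_2}+\partial_{w_2})\,\big[K\,f(u_1,u_2,z_3,\dots)\big]\Big|_{u=w=0},
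$$

where

$$
K=A(z_1z_2+w_1w_2)+B(z_1w_2+z_2w_1)+C(z_1w_1+z_2w_2).
$$

The quadratic form $2K$ has eigenvalues $A+B+C$, $A-B-C$, $B-A-C$ and $C-A-B$. For $|\Delta|\le1$ we have $B-C\le A\le B+C$, so only the first is positive.

Suppose that $K(x+iy)=0$ with $x,y$ real and all components of $y$ positive. Then $K(x)=K(y)>0$, and $x$ and $y$ are $K$-orthogonal. This would make $K$ positive definite on a plane, which is impossible. Hence $K$ is stable.

Each operation $(\partial_u+\partial_w)|_{u=w=0}$ amounts to setting $w=u$, differentiating, and putting $u=0$. The two-spin exponential thus preserves stability; its output is nonzero because it is invertible. A longitudinal field only rescales variables by positive numbers. The Trotter formula and invertibility now give (4).

We need one more property. As a function of $z_a$, with the other variables in the upper half plane, a stable $f$ has no zero in that half plane. Hence $\mathrm{Im}(\partial_af/f)\le0$ there, and by continuity

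$$
\mathrm{Im}\left[\overline{f(x)}\,\partial_af(x)\right]\le0\qquad\text{for all }x\in\mathbb R^n. \tag{5}
$$

## III. Analytical approach and results

### A. Finite size spectrum

Let $E(M)$ be the lowest energy of (1) in the sector $M$. For $|M|<M_S$, let $\gamma_L(M)>0$ be the gap to the next level of the same sector. The magnetization step at $M$ has edges and width

$$
h^L_-=E(M)-E(M-1),\quad h^L_+=E(M+1)-E(M),\quad W_L(M)=h_+^L-h_-^L .
$$

Our basic result is

$$
\boxed{\,0\le W_L(M)\le2\gamma_L(M)\,} \tag{6}
$$

**Lower bound.** Let $\Omega_N$ be the sum of all the monomials of degree $N$. The polynomial $\prod_a(1+z_a)=\sum_N\Omega_N$ is physical and stable. Apply $e^{-t\tilde H}$ and set all variables equal to $z$. The result is

$$
\sum_NZ_N(t)z^N,\qquad Z_N(t)=\langle\Omega_N|e^{-t\tilde H}|\Omega_N\rangle>0 .
$$

This polynomial is real and stable, so all its zeros are real. Newton's inequalities give $Z_N^2\ge Z_{N-1}Z_{N+1}$. Since $\langle\Omega_N|\psi_M\rangle>0$, we have $-t^{-1}\ln Z_N\to E(M)$ as $t\to\infty$. Thus $E(M)$ is convex, which is the lower bound.

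**Upper bound.** Fix $M$, abbreviate $\gamma=\gamma_L(M)$ and $W_L=W_L(M)$, and suppose that $\gamma<W_L/2$. Put

$$
G=\tilde H-E(M)-\tfrac12(h_+^L+h_-^L)(\hat M-M).
$$

By convexity, $G\ge W_L/2$ on every sector other than $M$. Let $\phi$ be a real eigenvector in the sector $M$ with $G\phi=\gamma\phi$, and consider the physical state

$$
f=i^{N-n}\prod_a(z_a+i)+i\epsilon\phi .
$$

In the upper half plane $|z+i|\ge\max(1,|z|)$, so the product dominates each monomial of $\phi$ in modulus. Hence $f$ is stable for small real $\epsilon$ of *either sign*.

The part of $f$ of degree $N$ is $\Omega_N+i\epsilon\phi$. Therefore, at fixed $L$,

$$
e^{-tG}f=R_t+i\epsilon e^{-\gamma t}\phi+O(e^{-W_Lt/2}).
$$

Here $R_t=e^{-tG}\Omega_N$ is real and tends to a positive multiple of $\psi_M$. By (4), we may insert this polynomial in (5), which gives

$$
\epsilon e^{-\gamma t}\,(R_t\,\partial_a\phi-\phi\,\partial_aR_t)(x)+O(e^{-W_Lt/2})\le0 .
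$$

Multiply by $e^{\gamma t}$ and let $t\to\infty$. Both signs of $\epsilon$ are allowed, so

$$
\psi_M\,\partial_a\phi-\phi\,\partial_a\psi_M=0\qquad\text{for every }a\text{ and every real }x.
$$

Then $\phi/\psi_M$ is constant on the positive orthant, and $\phi$ is a multiple of $\psi_M$. This contradicts $\gamma>0$ and proves (6).

The proof applies unchanged to any connected bipartite lattice, with bond-dependent positive couplings and site-dependent longitudinal fields. In that generality it is sharp: two spins $1/2$ have $W_L(0)=1+\Delta$ and $\gamma_L(0)=1$.

**The gap in a field.** For $h^L_-\le h\le h^L_+$, convexity shows that the cheapest change of magnetization is by $\pm1$. Its cost is at most $W_L/2$. By (6), no excitation within the sector costs less. The full gap of $H-h\hat M$ is therefore exactly

$$
\Gamma_L(h)=\min\,(h-h_-^L,\;h_+^L-h). \tag{7}
$$

**Steps at noninteger $S-m$.** We introduce

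$$
X=S(S+1),\qquad\kappa=4\pi^2X,\qquad U=\exp\Big(\frac{i\pi}L\sum_jjS^z_j\Big).
$$

The inequalities $\pm2S_j^\alpha S_k^\alpha\le(S_j^\alpha)^2+(S_k^\alpha)^2$ show that each exchange term of (1), and also its $xy$ part, has norm at most $X$.

Now we use the twist of Refs. [1,2]. The average of $U^2HU^{-2}$ and $U^{-2}HU^2$ is $H$ with its $xy$ part multiplied by $\cos(2\pi/L)$. It differs from $H$ by at most $2\pi^2X/L$ in norm. Translation by one site multiplies $U^{\pm2}$ by $e^{\pm2\pi i(S-M/L)}$. If this factor is not 1, both twisted states are orthogonal to the lowest state of the sector, so $\gamma_L(M)\le2\pi^2X/L$. With (6),

$$
0\le W_L(M)\le\frac\kappa L\qquad\text{if }S-M/L\notin\mathbb Z . \tag{8}
$$

### B. Infinite chain

Let $p_L(h)$ be the ground-state energy per site of $H-h\hat M$. A ring of $rL$ sites becomes $r$ rings of $L$ sites when $r$ bonds are removed and $r$ are added. Hence $|p_{rL}-p_L|\le2X/L$. Comparing two sizes through their product shows that $p_L$ converges, and its limit $p$ obeys $|p-p_L|\le2X/L$ for all $h$.

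Let $e_L(m)$ be the linear interpolation of $E(mL)/L$. Since it is convex, $e_L(m)=\sup_h[p_L(h)+hm]$. It therefore converges to a convex function $e(m)$, with

$$
|e_L(m)-e(m)|\le2X/L . \tag{9}
$$

The magnetization $m$ is realized between the fields $h_\pm=e'(m\pm0)$. The plateau width is $W=h_+-h_-$.

**Quantization.** Take a closed interval of $m$ between consecutive integer values of $S-m$. By (8), the sequence $E(M)-\kappa M^2/2L$ is concave there, and so is the limit $e(m)-\kappa m^2/2$. As $e$ is also convex, it is differentiable inside the interval, and

$$
0\le e'(m_2)-e'(m_1)\le\kappa\,(m_2-m_1)\qquad(m_1<m_2). \tag{10}
$$

We conclude that *there is no plateau unless $S-m$ is an integer*. No assumption on the period of the ground state has been made.

**Finite-size error of the width.** From here on, $m_0$ satisfies $S-m_0\in\mathbb Z$ and $|m_0|<S$. We put $M_0=m_0L$, and $W$, $W_L$ and $\gamma_L$ refer to this magnetization. For an integer $1\le k\le L$,

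$$
F_L(k)\equiv E(M_0+k)+E(M_0-k)-2E(M_0)=\sum_{|j|<k}(k-|j|)\,W_L(M_0+j).
$$

All terms with $j\ne0$ obey (8). Similarly, (10) controls $F(x)=e(m_0+x)+e(m_0-x)-2e(m_0)$ for $0<x\le1$. We obtain

$$
0\le\frac{F_L(k)}k-W_L\le\frac{\kappa k}L,\qquad0\le\frac{F(x)}x-W\le\kappa x . \tag{11}
$$

By (9), $|F_L(k)-LF(k/L)|\le8X$. Hence $|W_L-W|\le\kappa k/L+8X/k$.

Choose $k=\lceil\sqrt L/\pi\rceil$. Then $k=y\sqrt L/\pi$ with $1\le y\le2$, and the bound equals $4\pi X(y+2/y)/\sqrt L$. Thus

$$
\boxed{\,|W_L-W|\le\frac{12\pi S(S+1)}{\sqrt L}\,} \tag{12}
$$

uniformly in the region (2). In particular, a plateau exists if and only if $W_L>12\pi S(S+1)/\sqrt L$ for some $L$.

**Continuity.** Take two points of (2) at distance $d=|\Delta-\Delta'|+|D-D'|\le1$. Their functions $e(m)$ differ by at most $Xd$. By (11), their widths differ by at most $\kappa x+4Xd/x$. The choice $x=\sqrt d/\pi$ gives

$$
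|W(\Delta,D)-W(\Delta',D')|\le8\pi S(S+1)\sqrt d . \tag{13}
$$

The plateau region is therefore open in (2), and a plateau never opens or closes by a jump. If $W\sim|D-D_c|^\nu$, then $\nu\ge1/2$.

**The gap.** Convexity and (9) imply $\limsup h_+^L\le h_+$ and $\liminf h_-^L\ge h_-$. Since $W_L\to W$, both edges converge.

Now fix $|h|$ below the saturation field $E(M_S)-E(M_S-1)=2S(1+\Delta)+(2S-1)D$. The ground state lies either in one of the sectors $M_0$, or in a sector where (7) and (8) give $\Gamma_L\le\kappa/2L$. Hence

$$
\lim_{L\to\infty}\Gamma_L(h)=
\begin{cases}\min(h-h_-,\,h_+-h)&\text{inside a plateau }(h_-,h_+),\\[2pt]0&\text{otherwise.}\end{cases} \tag{14}
$$

Inside a plateau, long rings thus have a unique, translation-invariant ground state with a uniform gap. The near degeneracy of a Néel or dimerized plateau cannot occur, even at $m=m_0$.

### C. Level crossings

Let $H^T$ be (1) with the twisted boundary condition $S^\pm_{L+1}=-S_1^\pm$. Let $E^T_\pm$ be its lowest energies at $M_0$ with parity $\pm1$ under $j\to L+1-j$. The method of Refs. [4,5] compares

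$$
\delta_\pm=E^T_\pm-E(M_0),\qquad\delta_2=F_L(2)/2 .
$$

It assigns the no-plateau, magnetized VBS or large-$D$ phase according to whether $\delta_2$, $\delta_-$ or $\delta_+$ is lowest.

The average of $UHU^{-1}$ and $U^{-1}HU$ is $H^T$ with its $xy$ part multiplied by $\cos(\pi/L)$. It differs from $H^T$ by at most $\kappa/8L$ in norm. The same holds with $H$ and $H^T$ interchanged.

Let $\Sigma_r$ be the sum of the $r$ lowest eigenvalues in the sector $M_0$. It is the minimum of the trace over $r$-dimensional subspaces, so it is concave and unitarily invariant. Therefore

$$
|\Sigma_r(H)-\Sigma_r(H^T)|\le\frac{r\kappa}{8L} . \tag{15}
$$

The gap within the sector is $\Sigma_2-2\Sigma_1$. Writing $\gamma_L^T$ for this gap of $H^T$, we find from (6) and (15)

$$
W_L\le2\gamma_L\le2\gamma_L^T+\kappa/L . \tag{16}
$$

If $\delta_+=\delta_-$, then $\gamma_L^T=0$ and $W_L\le\kappa/L$. If $\delta_2\le\min\delta_\pm$, then (11) and (15) give $W_L\le\delta_2\le\kappa/8L$. In either case, (12) and $L\ge4$ yield

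$$
W\le\frac{60\,S(S+1)}{\sqrt L} . \tag{17}
$$

Together with (13), this proves three statements.

1. If $\delta_2$ is lowest for infinitely many $L$, there is no plateau.
2. The width vanishes at every limit, as $L\to\infty$, of the crossing points that define $D_{c1}$ or $D_{c2}$.
3. Suppose $\delta_+-\delta_-$ has opposite signs at two points for infinitely many $L$. Then $W$ goes continuously to zero somewhere on every path joining them in (2).

For the third statement, the path contains a crossing for each such $L$, and we take a convergent subsequence. Tasaki [20] obtained related obstructions from the twist operator. Such index arguments by themselves allow a discontinuous change of the ground state in place of a closing gap. Here the gap must close.

### D. Existence of the plateaus

Let $\beta(s)$ be a nondecreasing function on $s=-S,\dots,S-1$. Define

$$
\mathcal B=\sum_jS_j^+\beta(S_j^z),\qquad a_s=X-s(s+1),\qquad c(s)=a_{s-1}\beta(s-1)-a_s\beta(s).
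$$

Values of $\beta$ outside its range always multiply zero. On one site,

$$
[S^-,S^+\beta(S^z)]=-c(S^z),\qquad[S^+,S^+\beta(S^z)]=-(S^+)^2\,[\beta(S^z+1)-\beta(S^z)].
$$

It follows that

$$
[\tilde H-h\hat M,\mathcal B]=\sum_jS_j^+q_j+\frac12\sum_j(S_j^+)^2\,[\beta(S_j^z+1)-\beta(S_j^z)]\,(S^-_{j-1}+S^-_{j+1}), \tag{18}
$$

where

$$
q_j=\beta(S_j^z)\left[D(2S_j^z+1)-h+\Delta(S^z_{j-1}+S^z_{j+1})\right]+\tfrac12\left[c(S^z_{j-1})+c(S^z_{j+1})\right].
$$

The second sum in (18) has nonnegative matrix elements. Suppose that, for all $-S\le s<S$ and $-S\le l\le S$,

$$
q(s,l)\equiv\beta(s)[D(2s+1)-h+2\Delta l]+c(l)>0,\qquad\beta(s)[D(2s+1)-h]>0 . \tag{19}
$$

Then $q_j$, an average of two values of $q$, is positive. Taking (18) between the positive vectors $\psi_{M+1}$ and $\psi_M$ gives

$$
[E(M+1)-E(M)-h]\,\langle\psi_{M+1}|\mathcal B|\psi_M\rangle>0 .
$$

So $h$ is not an edge of any step.

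Now multiply all exchange terms by $\lambda\in(0,1]$. This replaces $q$ by a convex combination of the two expressions in (19), so no edge crosses $h$ as $\lambda$ varies. At $\lambda=0$ the step at $M_0$ is $|h-2Dm_0|<D$. Hence every field in this range that satisfies (19) lies in $(h_-^L,h_+^L)$, for every $L$.

**General $S$.** Take $\beta(s)=1$ for $s\ge m_0$ and $\beta(s)=-1$ otherwise. Then $c(m_0)=-2(X-m_0^2)$, and $c(l)=2l\,\mathrm{sgn}(l-m_0)$ for $l\neq m_0$. Since $X-m_0^2\ge|m_0|$, we have $c(l)-c(m_0)\ge2|l-m_0|$, and so $q(s,l)\ge q(s,m_0)$.

All the conditions hold when $|h-2(D+\Delta)m_0|<D-2(X-m_0^2)$. Thus

$$
W\ge2D-4\left[S(S+1)-m_0^2\right]. \tag{20}
$$

For $D>2S(S+1)$, integrality of $S-m$ is therefore both necessary and sufficient for a plateau.

**$S=3/2$ at $M_S/3$.** For $v>0$, take $\beta=(-v-\frac13,\,-v,\,1)$ at $s=-\frac32,-\frac12,\frac12$. Then $c(\frac12)=-4v-3$, and

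$$
c(l)-c(\tfrac12)=7v+4,\ \ 5v+2,\ \ 4v+6\qquad\text{for }l=-\tfrac32,\ -\tfrac12,\ \tfrac32 .
$$

Since $|\beta|\le1+v$, we again have $q(s,l)\ge q(s,\frac12)$. All the conditions then hold if

$$
\Delta+4+3/v<h<2D+\Delta-3-4v .
$$

A suitable $v$ exists when $h-\Delta-4$ and $2D+\Delta-3-h$ are positive and their product exceeds 12. This window is centered at $h=D+\Delta+\frac12$, and its length gives

$$
W\ge\sqrt{(2D-7)^2-48}\qquad\text{for }D>\tfrac72+2\sqrt3\approx6.96 . \tag{21}
$$

## IV. Summary and discussion

The inequality (6) controls the magnetization process of the chain (1) for every spin in the region (2). For $S=3/2$ we have proved the following.

- The only possible plateau with $0\le M<M_S$ is at $M_S/3$. The plateaus with $p=2$ of Ref. [8] cannot extend into (2).
- The plateau and the gap appear together, and the gap is given exactly by (14).
- The width is continuous in $\Delta$ and $D$, and differs from its finite-size value by at most $45\pi/\sqrt L$.
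- The width vanishes at the limits of both kinds of crossing used in Ref. [4], and it is positive in the range (21).

For any half-odd-integer $S$, (8) at $M=0$ also gives $E(1)-E(0)\le2\pi^2S(S+1)/L$. The Heisenberg chain therefore has no spin gap. This excludes the gapped dimerized alternative left open by the Affleck-Lieb theorem [21]. We know of no earlier proof for $S\ge3/2$.

The existence of two distinct $M_S/3$ plateau phases can be proved outright if we add a staggered field,

$$
H_g=H+g\sum_j(-1)^jS_j^z,\qquad S=\tfrac32,\quad D>10,\quad0\le g\le2D .
$$

Equations (6), (9) and (16) are unchanged. Translation by two sites gives (8) for $0<|M-M_0|<L/2$. Only this range entered (12), so $W_L$ converges uniformly in $g$ to a continuous function $W(g)$.

Put $m_j=\frac12$ at $g=0$, and $m_j=\frac12-(-1)^j$ at $g=2D$. At both ends we use (18) with $\beta_j(s)=\mathrm{sgn}(s-m_j+\frac12)$, adding $g(-1)^j$ inside the first bracket of $q_j$. The on-site terms contribute at least $D-|h-D|$ to $q_j$. The term with $\Delta$ contributes at least $-3$, and $c\ge-7$. Hence $W_L\ge2(D-10)$ for every exchange strength $0\le\lambda\le1$. By (16), for large $L$ the lowest twisted level stays nondegenerate as $\lambda\to0$.

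The twisted Hamiltonian commutes with $Q=e^{i\pi(S_L^z-1/2)}I$, where $I$ is the reflection $j\to L-j$ modulo $L$, and $Q^2=1$. At $\lambda=0$ the lowest state is the product state $S_j^z=m_j$. It has $Q=+1$ for $g=0$ and $Q=-1$ for $g=2D$, and these values persist to $\lambda=1$.

The lowest levels with $Q=\pm1$ must therefore cross at some $g_L$, for every large $L$. By (12), (16) and continuity, $W(g_c)=0$ for some $0<g_c<2D$. Thus the two plateau phases are separated by a continuous closing of the width. The distinction by a site-centered reflection follows the idea of Fuji, Pollmann and Oshikawa [22] for $S=1$.

Several conclusions of Ref. [4] remain numerical. We have not proved that the crossings at $g=0$ persist for all $L$, or that $W>0$ in the intermediate region. We have not derived the values of $D_{c1}$ and $D_{c2}$ or the universality classes, and the threshold in (21) lies far above $D_{c2}$. Equation (12) reduces the existence of any plateau to a finite calculation, although the required size is very large when the plateau is narrow.

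## References

1. M. Oshikawa, M. Yamanaka and I. Affleck, Phys. Rev. Lett. **78**, 1984 (1997).
2. E. Lieb, T. Schultz and D. Mattis, Ann. Phys. (N.Y.) **16**, 407 (1961).
3. T. Sakai and M. Takahashi, Phys. Rev. B **57**, R3201 (1998).
4. A. Kitazawa and K. Okamoto, Phys. Rev. B **62**, 940 (2000); cond-mat/9911364.
5. K. Nomura and A. Kitazawa, J. Phys. A **31**, 7341 (1998).
6. S. Takayoshi, K. Totsuka and A. Tanaka, Phys. Rev. B **91**, 155136 (2015).
7. T. Sakai, K. Okamoto and T. Tonegawa, Phys. Rev. B **100**, 054407 (2019).
8. T. Kawatsu *et al.*, arXiv:2505.02113.
9. T. Kennedy and H. Tasaki, Commun. Math. Phys. **147**, 431 (1992).
10. OpenAI, *The periodic spin-one Haldane gap*, preprint (September 24, 2026).
11. S. Lu, arXiv:2611.11049.
12. H. Tasaki, arXiv:2610.34330.
13. T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).
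14. B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605.
15. C. Rayudu and J. Takahashi, arXiv:2607.10765.
16. S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401.
17. E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).
18. D. G. Wagner, Bull. Amer. Math. Soc. **48**, 53 (2011), Sec. 2.
19. J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009).
20. H. Tasaki, Phys. Rev. Lett. **121**, 140604 (2018).
21. I. Affleck and E. H. Lieb, Lett. Math. Phys. **12**, 57 (1986).
22. Y. Fuji, F. Pollmann and M. Oshikawa, Phys. Rev. Lett. **114**, 177204 (2015).
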